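# An index for beyond-cohomology SPT states in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define indices for invertible states of bosonic lattice systems with a finite on-site symmetry in any dimension $d$. They are labelled by closed $(d+1)$-manifolds, and on exactly solvable states they equal the conjectured partition functions. It follows that for the symmetry $G_0\times\mathbb Z_2^T$ the whole group predicted by the cobordism conjecture is a direct summand of the group of lattice phases. Without symmetry, all predicted phases of finite order exist and are distinct, beginning with the $w_2w_3$ phase in $d=4$. For every finite group, different 2-primary group cohomology classes give different phases.

## 1 Introduction

Two states of a quantum lattice system are in the same phase if a local Hamiltonian evolution turns one into the other, possibly after unentangled spins are added. The phases that have an inverse under stacking form an abelian group [1]. If states and evolutions must respect a symmetry $G$, one obtains the group of invertible symmetry protected (SPT) phases.

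Many such phases are constructed from classes in $H^{d+1}(G,U(1))$ [2]. Kapustin [3] and Freed and Hopkins [4] conjectured that the complete answer is given by bordism invariants of $(d+1)$-manifolds, which play the role of partition functions. This conjecture has two halves: every predicted invariant should give a separate lattice phase, and there should be no other phases. Already the first half is difficult, because a state on $\mathbb Z^d$ comes with no rule for placing it on a curved or unorientable spacetime.

Cohomological indices are known in one and two dimensions [5–7]; see [5, 8] for completeness results. In [6] the extension to higher dimensions and to phases beyond cohomology was left open, the obstacle being the unknown structure of lower-dimensional invertible states. Invertible phases have since been organized into a spectrum [9, 10], but its homotopy groups in higher dimensions are not known. Solvable models for Stiefel–Whitney actions were proposed in [11–13]. Formulas that extract partition functions from wave functions have been proposed and checked on models [14, 15], including the $w_2w_3$ model. To our knowledge, they are not known to be invariant under general local evolutions.

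In this paper we prove the following in every dimension $d\ge1$ (Theorem 3).

- For any finite $G_0$, the predicted group $\mathrm{Hom}(\Omega^O_{d+1}(BG_0),U(1))$ is a direct summand of the group of phases with symmetry $G_0\times\mathbb Z_2^T$. This is the entire first half of the conjecture for these symmetries.
- Without symmetry, the dual of the torsion subgroup of $\Omega^{SO}_{d+1}$ embeds in the group of invertible phases.
- For any finite $G$, the construction of [2] is injective on the 2-primary part of $H^{d+1}(G,U(1))$.

We do not prove the second half of the conjecture.

The index is a Berry phase. Following Kitaev [1], we replace an invertible state by a loop of states in $\mathbb R^{d+1}$ that pumps it to a boundary. We transport this loop to a closed manifold $M$ along a map $M\to\mathbb R^{d+1}$ with folds, in the spirit of [16]. Across a fold the two sheets are joined by canonical purification, which Sopenko used for two-dimensional states [17]. Purification along a fixed cut can create long-range entanglement, as Bravyi's example in [17] shows. We avoid this by choosing the cut at random. No classification of lower-dimensional phases is needed.

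Section 2 describes the setting and states two main lemmas. Section 3 defines the index, evaluates it on solvable states and derives the results above. The lemmas are proved in Appendices A and B.

## 2 Preliminaries

### 2.1 States and phases

Sites are the unit cubes of $\mathbb R^d$, and distances are taken between their centers in the sup norm. Any Delone lattice can be brought to this form by merging sites. The on-site Hilbert spaces have bounded dimension.

A finite group $G$ acts on each site. A fixed homomorphism $G\to\mathbb Z_2$ specifies which elements are antiunitary, and it twists the coefficients $\mathbb Z$ and $U(1)$ in the (co)homology of $G$. An operator is *symmetric* if it commutes with this action. We write $\mathbb Z_2^T$ for the group generated by an antiunitary involution.

As in [6], a locally generated automorphism (LGA) is the time-one evolution by a Hamiltonian $\sum_jF_j(s)$ with uniformly bounded terms and tails $O(r^{-\infty})$. It is equivariant if every $iF_j(s)$ is symmetric. Two invariant pure states are in the same phase if an equivariant LGA relates them after stacking with products of invariant vectors. We denote the group of invertible phases by $\Phi^*_G(d)$.

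We embed all on-site spaces into one representation $V$ with an invariant unit vector $|0\rangle$, and write $\mathbf 0$ for the corresponding product state. We enlarge $V$ whenever convenient, extending gates by the identity. After an enlargement, any two embeddings differ by an on-site equivariant LGA.

The following fact comes from the Lieb–Robinson bound [18] and the block decomposition of [19].

**Lemma 2.1.** Let $\alpha$ be an equivariant LGA and $c>0$. There are circuits $U_n$ of bounded depth such that $\|\alpha(a)-U_n^*aU_n\|\le O(n^{-\infty})\|a\|$ for all $a$ supported in $[-cn,cn]^d$. Each gate is a forward or backward evolution by the part of the Hamiltonian supported in a box of diameter $O(\sqrt n)$.

### 2.2 Local states

From now on $D=d+1$, and all objects depend on a large integer $n$. We write $\approx$ for equality up to $O(n^{-\infty})$, in trace norm for density matrices. Each argument involves polynomially many objects with uniform estimates, so such errors can be summed.

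A length is *short* if it is $O(\sqrt n\log^Cn)$ for some $C$. The symbol $\Gamma^+$ denotes a neighborhood of $\Gamma$ of short radius, which may change from line to line. A box is *small* if its diameter is at most $cn^{2/3}$. A unitary on finitely many sites has *range* $r$ if conjugation by it and by its inverse enlarges supports by at most $r$.

A *local state* $\psi$ on a region of diameter $O(n)$ in $\mathbb R^D$ assigns a density matrix $\psi_\Gamma$ to each small box $\Gamma$ in the region, compatibly with partial traces up to $\approx$. It is *invertible with range* $r$, for a short $r$, if for each $\Gamma$
$$\psi_\Gamma\otimes\psi'_\Gamma\approx(U\mathbf 0)_\Gamma. \tag{1}$$
Here $\psi'_\Gamma$ is a density matrix of ancillas of bounded on-site dimension, $U$ has range $r$ and may depend on $\Gamma$, and subscripts denote marginals.

The constructions below decrease $c$ and remove a boundary layer of width $o(n)$ from the region. They are applied a bounded number of times, so we do not record these losses.

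### 2.3 Doubling

We cut along unions of *bricks*. Given $k$, fix a large integer $p$. A family of bricks $\mathcal B_i$, $1\le i\le k$, consists of the cubes of side $2p$ centered at $p\mathbb Z^D$, each enlarged in all directions by an even integer in $(0,p/4)$. This integer is an injective function of $i$ and of the center modulo $4p$.

Two distinct bricks that meet never have facets in a common hyperplane. Near a boundary point, a union $X_i$ of bricks from $\mathcal B_i$ is therefore $\{\chi_i\ge0\}$, where $\chi_i$ is a maximum of minima of distinct signed coordinates. Different $i$ use different coordinates, and $\chi_i$ grows at unit rate along the sum of its inward normals. Hence:

**(T)** Near each point, the functions $\chi_i$ that vanish there are part of a piecewise linear coordinate system.

Fix one family, and let $[Y]$ be the union of its bricks with centers in $Y$. For a short length $r\ge\sqrt n$ put
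$$m=\lceil\log^2n\rceil,\qquad s=32\cdot11^D\,r,\qquad \ell=ms,\qquad R_j=3\ell+js .$$
Let $\beta_j(u)$ equal $1$ for $u\le R_j+s/4$, equal $0$ for $u\ge R_j+s/2$, and be linear in between. With independent uniform bits $t_{x,j}\in\{0,1\}$ define
$$h(y)=8r\sum_{x\in\ell\mathbb Z^D}\ \sum_{j=1}^m t_{x,j}\,\beta_j(|y-x|).$$
This random function is 1-Lipschitz, and $0\le h\le\ell/4$.

For a 1-Lipschitz function $\phi$ and a finite set $S\subset\ell\mathbb Z^D$ put
$$X=[\{\phi>h\}],\qquad Y_S=\big[\{y:\ \min(\phi(y),\,2\ell-\mathrm{dist}(y,S))>h(y)\}\big].$$
Color $\ell\mathbb Z^D$ by classes modulo $20\ell$ and order the colors. Call $S$ *closed* if with each point it contains all points of earlier color within distance $10\ell$. Let $S(\Gamma)$ be the smallest closed set containing all grid points within $5\ell$ of $\Gamma$. Then $Y(\Gamma):=Y_{S(\Gamma)}$ lies within $O(\ell)$ of $\Gamma$, and it coincides with $X$ within distance $\ell$ of $\Gamma$.

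The canonical purification of a density matrix $\rho$ on $\mathcal H$ is the unit vector $\rho^{1/2}\in\mathcal H\otimes\bar{\mathcal H}$. We define the *double* of a local state, with on-site space $V\otimes\bar V$, by
$$(\mathcal D_\phi\psi)_\Gamma:=\big(\psi_{Y(\Gamma)}^{1/2}\otimes\mathbf 0\big)_\Gamma, \tag{2}$$
where $\mathbf 0$ fills the sites outside $Y(\Gamma)$. The following properties are immediate from (2).

- It depends only on $\psi$, $\phi$ and $h$ on $\Gamma^+$.
- It respects tensor products and on-site linear or antilinear isometries preserving $|0\rangle$.
- It is invariant under the antiunitary exchange of $V$ and $\bar V$.
- Changing $\psi$ by $\varepsilon$ changes it by at most $2\sqrt\varepsilon$, because $\|\rho^{1/2}-\sigma^{1/2}\|_2^2\le\|\rho-\sigma\|_1$.

**Lemma 2.2.** Let $\psi$ be invertible with range $r$.

1. With probability $1-O(n^{-\infty})$ there is a unitary $W$ of range $O(\ell)$ such that $(\mathcal D_\phi\psi)_\Gamma\approx(W\mathbf 0)_\Gamma$ for all $\Gamma$. In particular, $\mathcal D_\phi\psi$ is an invertible local state.
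2. If $\phi>\ell$ on $\Gamma^+$, then $(\mathcal D_\phi\psi)_\Gamma\approx\psi_\Gamma\otimes\bar\psi_\Gamma$. If $\phi<0$ on $\Gamma^+$, then $(\mathcal D_\phi\psi)_\Gamma=\mathbf 0_\Gamma$.

The proof is in Appendix A.

**Corollary 2.3.** Let $\psi$ be an invertible local state on $\mathbb R^D$ whose on-site spaces are one-dimensional outside a box of side $O(n)$. There are a unit vector $\xi$ with $\xi_\Gamma\approx\psi_\Gamma$ and a short length $R$ with the following properties.

1. If a unit vector $\eta$ satisfies $\|\eta_\Gamma-\psi_\Gamma\|_1\le\varepsilon$ on all boxes of diameter $R$, then $1-|\langle\xi,\eta\rangle|^2\le O(n^D\varepsilon)+O(n^{-\infty})$.
2. Marginals of $\xi$ on sets more than $R$ apart factorize up to $\approx$.
3. If a second such local state agrees with $\psi$ on all small boxes disjoint from a set $E$, then its vector is $\xi'\approx u\xi$ for a unitary $u$ supported in $E^+$.

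*Proof.* Apply Lemma 2.2 with the constant $\phi=2\ell$ and a good choice of bits. Then $W\mathbf 0$ has local marginals $\psi\otimes\bar\psi$. The projections $q_x=W(1-|0\rangle\langle0|_x)W^*$ have short supports, and
$$1-W|\mathbf 0\rangle\langle\mathbf 0|W^*\le\sum_xq_x. \tag{3}$$
Let $\sigma$ be the marginal of $W\mathbf 0$ on the first copy. By (3), $\sigma\otimes\bar\sigma\approx W\mathbf 0$, so $\sigma$ is $\approx$ a pure state $\xi$. This gives (2) of the corollary. Evaluating the inequality on $\eta\otimes\bar\xi$ gives the first claim.

For the last claim, $W^*(\xi'\otimes\bar\xi)$ is $\approx\mathbf 0$ outside $E^+$. Hence $\xi$ and $\xi'$ have the same marginal outside a larger $E^+$, and Uhlmann's theorem gives $u$. ∎

### 2.4 Folded manifolds

A *folded manifold* is a closed smooth $D$-manifold $M$ with closed hypersurfaces $H_1,\dots,H_k$, called mirrors, and a map $f:M\to\mathbb R^D$ of the following form. Near a point lying exactly on the mirrors with $i\in I$, there are coordinates in the source and the target such that
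$$H_i=\{y_i=0\},\qquad f(y,z)=\big((y_i^2)_{i\in I},\,z\big).$$
The sign change $y_i\mapsto-y_i$ defines a reflection $\tau_i$ near $H_i$. Using a partition of unity, fix functions $\phi_i\ge0$ on $M$ that locally factor smoothly through $f$, vanish only on $H_i$, and are positive multiples of $y_i^2$ near it.

A *$G$-structure* on $M$ is a principal $G$-bundle $\tilde M\to M$ with an orientation of $\tilde M$ that is reversed exactly by the antiunitary elements. For unitary $G$ the resulting bordism group is $\Omega_D^{SO}(BG)$. For $G=G_0\times\mathbb Z_2^T$ with $G_0$ unitary it is $\Omega_D^O(BG_0)$.

**Lemma 2.4.** Let $D\ge2$.

1. Every class in $\Omega_D^O(BG_0)$ is represented by a folded manifold.
2. So is every element of order two in $\Omega_D^{SO}(BG)$.
3. The fundamental classes of folded manifolds with $G$-structure generate a subgroup of odd index in $H_D(BG,\mathbb Z)$.

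The proof is in Appendix B.

## 3 The index

### 3.1 Definition

Fix a folded manifold $M$ with a $G$-structure, rescaled so that $f(M)\subset(1,2)^D$. Call a local state $\Psi$ on $[n,2n]^D$ *admissible* if it is $G$-invariant and invertible with range $O(\sqrt n)$. We first transport admissible states to $M$.

Consider the points $p\in M\setminus\bigcup H_i$ for which $nf(p)$ is the center of a site. To a lift $\tilde p\in\tilde M$ attach $V$ if $f$ preserves orientation at $\tilde p$, and $\bar V$ otherwise. The action of $G$ identifies these spaces linearly, which defines a Hilbert space $V_p$. We regard $V_p$ as a tensor factor of the site $nf(p)$. Thus all distances are still measured in $\mathbb R^D$.

Cover $f(M)$ by finitely many balls $\mathcal O$, called charts, such that $f^{-1}(\mathcal O)$ is a disjoint union of pieces
$$P=\{(x,y)\in\mathcal O\times\mathbb R^I:\ y_i^2=\phi_i(x)\}.$$
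Here the $\phi_i$ with $i\in I$ are extended to $\mathcal O$, and we scale them to be 1-Lipschitz. We take the charts so small that the bundle is trivial on each piece and the other $\phi_j$ are bounded away from zero on it.

Let $\mathcal D_i$ be the doubling with
$$\hat\phi_i(x)=n\phi_i(x/n)-n^{3/4},\qquad r_i=\sqrt n\log^{3i}n,$$
with the bricks $\mathcal B_i$, and with its own independent bits. The same bits are used in all charts and pieces. On a piece $P$, apply the $\mathcal D_i$ with $i\in I$ to $\Psi$ in increasing order of $i$. Lemma 2.2 applies at each step, since $r_i\log^2n=o(r_{i+1})$. All statements below hold with probability $1-O(n^{-\infty})$.

The result has $2^{|I|}$ layers, which we identify with the sheets of $P$ according to the signs of the $y_i$. We use any lift of $P$ to $\tilde M$, and conjugate the result if $f$ reverses orientation on the positive sheet. Over sites where $P$ has no sheets the result is $\mathbf 0$, and we discard it. Let $\Psi^M$ be the tensor product over all pieces.

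**Lemma 3.1.** $\Psi^M$ is a well-defined invertible local state on $\mathbb R^D$. In each chart there is an on-site antiunitary operator $J$ that preserves $\Psi^M$ for every admissible $\Psi$.

*Proof.* The choice of lift does not matter because $\Psi$ is $G$-invariant. The signs of the coordinates $y_i$ do not matter because of the exchange symmetry of (2).

To compare charts, fix a small box $\Gamma$. A sheet on which some $\hat\phi_i$ falls below $-n^{3/4}/2$ over $\Gamma$ carries $\mathbf 0$ in any chart. All other sheets extend over $\Gamma^+$. If $\hat\phi_i>n^{3/4}$ over the center of $\Gamma$, Lemma 2.2(2) lets us replace $\mathcal D_i$ by the tensor product with the conjugate. What remains is a product over the groups of sheets related by the remaining reflections $\tau_i$, each group carrying the corresponding iterated double. This description does not involve a chart. Invertibility is a local condition, so it follows from Lemma 2.2(1).

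On a piece with $I\neq\emptyset$, let $J$ be the antiunitary exchange across one mirror. On a piece with $I=\emptyset$, use an antiunitary element of $G$ if there is one. If there is none, $M$ is oriented and $f$ has degree zero. The pieces with $I=\emptyset$ then carry equally many copies of $\Psi$ and $\bar\Psi$, and $J$ exchanges them in pairs. ∎

Put $K=2^k(D+1)$. Two admissible states are *adjacent* if they differ by $O(n^{-K})$ on every small box and agree on the small boxes disjoint from some set of short diameter. The transported states then differ by $O(n^{-D-1})$. By Corollary 2.3, their vectors have overlap of modulus $1-O(1/n)$.

A *loop* is a polynomially long sequence $\Psi_0,\dots,\Psi_N\approx\Psi_0$ of admissible states in which consecutive terms are adjacent. Let $\xi_t$ be the vector of $\Psi_t^M$, with $\xi_N=\xi_0$. The *holonomy* of the loop is
$$z_M=\prod_{t=1}^N\frac{\langle\xi_t,\xi_{t-1}\rangle}{|\langle\xi_t,\xi_{t-1}\rangle|}\in U(1).$$
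Inner products are antilinear in the first argument.

**Lemma 3.2.** If two loops are adjacent term by term, their holonomies agree up to $\approx$.

*Proof.* The ratio of the holonomies is a product over squares of adjacent states. Let $\xi_1,\dots,\xi_4$ be the vectors of one square. It suffices to show that
$$b=\langle\xi_1,\xi_2\rangle\langle\xi_2,\xi_3\rangle\langle\xi_3,\xi_4\rangle\langle\xi_4,\xi_1\rangle$$
is real up to $\approx$, since $b$ is close to $1$.

By Corollary 2.3(3), $\xi_a\approx u_a\xi_1$, where the $u_a$ are supported in a union $E$ of at most four sets of short diameter. Enclose the $R$-neighborhood of $E$ in a union $Q$ of at most four boxes of short diameter that are more than $R$ apart. Each box lies in a chart. The product $J$ of the corresponding antiunitaries preserves the marginals of all the $\xi_a$ on $Q$, by Corollary 2.3(2).

Put $u_a'=Ju_aJ^{-1}$. The vector $u'_a\xi_1$ has the same marginals as $\xi_a$ both on $Q$ and on the complement of $E$. By Corollary 2.3(1), it equals $\xi_a$ up to a phase. These phases cancel in $b$, so
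$$b\approx\prod_a\langle\xi_1,u_a'^*u'_{a+1}\xi_1\rangle\approx\prod_a\overline{\langle\xi_1,u_a^*u_{a+1}\xi_1\rangle}\approx\bar b.\qquad∎$$

A *process* is a circuit of bounded depth in a box of side $O(n)$ in $\mathbb R^D$, with gates of diameter $O(\sqrt n)$. Each gate is given as a product of polynomially many symmetric unitaries on its support, each within $n^{-K}$ of the identity. Applying these factors to $\mathbf 0$ one at a time gives states $\Psi_0=\mathbf 0,\dots,\Psi_N$. The circuits of Lemma 2.1 become processes when their time intervals are subdivided.

A process *creates* a $d$-dimensional state $\psi$ if no gate meets $\{x_D<-n\}$ and $\Psi_N\approx\psi\otimes\mathbf 0$ on $[-4n,4n]^D$. Here $\psi$ occupies the layer $0\le x_D\le1$. On $[n,2n]^D$ the states of such a process form a loop.

**Theorem 1.** Every state $\psi$ with phase in $\Phi_G^*(d)$ is created by a process. Up to $\approx$, the holonomy $z_M$ depends only on $\psi$ and not on the process.

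*Proof.* Let $\psi'$ be an inverse of $\psi$, and number the layers by $x_D$. By Lemma 2.1 we can prepare $\psi\otimes\psi'$ over $[-5n,5n]^d$ on the pairs of layers $(0,1),(2,3),\dots$, up to height $5n$. Next we undo this preparation on the pairs $(1,2),(3,4),\dots$. This creates $\psi$.

Given two processes creating $\psi$, follow the first by the inverse of the second. The combined process ends in $\mathbf 0$ on $[-3n,3n]^D$, and its holonomy is the ratio of the two holonomies. We show that this ratio is $\approx1$.

Add to each site a buffer in the state $|0\rangle$. The contents of one copy of $V$ can be moved to an empty copy by the symmetric rotation
$$v\otimes|0\rangle\mapsto\cos\theta\ v\otimes|0\rangle+\sin\theta\ |0\rangle\otimes v\qquad(v\perp|0\rangle),$$
which fixes $|0\rangle\otimes|0\rangle$. Using these rotations in small steps, one pair of copies at a time, translate all the $\Psi_t$ upward by one layer. Repeat this $3n+1$ times.

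Every intermediate state is a circuit of depth two applied to a translate of $\Psi_t$. We therefore get polynomially many loops on $[n,2n]^D$, each adjacent to the next. The last loop is constant, because the process does not act below $-n$. Lemma 3.2 finishes the proof. ∎

To obtain a number, consider the sets of pairs ($n$, choice of bits) whose slice at $n$ has probability $1-O(n^{-\infty})$. They form a filter. Fix an ultrafilter containing it, and define the **index**
$$Z_M(\psi):=\lim z_M\in U(1).$$

### 3.2 Basic properties

**Proposition 3.3.** $Z_M$ is a homomorphism $\Phi_G^*(d)\to U(1)$.

*Proof.* Enlarging $V$ does not affect (2). Suppose two states are related by an equivariant LGA. Take a process creating the first and append the circuit of Lemma 2.1 in layer $0$. The new process creates the second state, and the added gates change nothing on $[n,2n]^D$. So $Z_M$ is an invariant of the phase.

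To create $\psi_1\otimes\psi_2$, run processes for $\psi_1$ and $\psi_2$ one after the other on two tensor factors. Since $\Psi\mapsto\Psi^M$ respects tensor products, the holonomies multiply. ∎

**Proposition 3.4.** If $G=G_0\times\mathbb Z_2^T$, then $Z_M$ takes the values $\pm1$.

*Proof.* The generator of $\mathbb Z_2^T$ is central, so it acts antiunitarily on every $V_p$ and preserves every $\Psi_t^M$. By Corollary 2.3(1) it preserves each $\xi_t$ up to a phase. Hence $z_M\approx\bar z_M$. ∎

### 3.3 Examples

We build an auxiliary state in dimension $D$ whose fields measure the Wu classes of space. The underlying gauge theory and its signs are those of [11, 13]. The $d$-dimensional examples will be domain walls of an on-site symmetry of this state.

A *cubed manifold* is a piecewise linear $D$-manifold glued from copies of the unit cubes of $\mathbb R^D$ along common faces. If $X$ is compact and cubed, so is its double $2X$. On every cubed manifold we use the pullback of a fixed triangulation of $\mathbb R^D$ that refines the cubes, has ordered vertices and is translation invariant.

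Cochains have coefficients in $\mathbb Z_2$. For a cochain $\nu$ of degree $e$ put
$$q_j(\nu)=\nu\cup_{e-j}\nu+\nu\cup_{e-j+1}\delta\nu .$$
Steenrod's coboundary formula gives, for a cocycle $\mu$ of the same degree,
$$\delta q_j(\nu)=q_j(\delta\nu),\qquad q_j(\nu+\mu)=q_j(\nu)+q_j(\mu)+\delta(\mu\cup_{e-j+1}\nu), \tag{4}$$
and $q_j(\mu)$ represents $Sq^j[\mu]$.

The fields are a $G$-valued function $g$ on vertices and, for each $1\le j\le D/2$, a $j$-cocycle $b_j$ and a $(D-j)$-cochain $\nu_j$. The Hilbert space of a cube has a basis labelled by the values of $(g,b,\delta\nu)$ on the closed cube. The group acts by left multiplication on $g$, combined with complex conjugation for antiunitary elements. For a closed cubed manifold $N$ define the unit vector
$$\Theta_N\propto\sum_{g,b,\nu}(-1)^{S_N(\nu,b)}|g,b,\delta\nu\rangle,\qquad S_N=\sum_j\int_N\big(q_j(\nu_j)+\nu_j\cup b_j\big).$$
Shifting $\nu_j$ by a cocycle $\mu$ changes $S_N$ by $\int_N(Sq^j\mu+\mu\cup b_j)$. So the sum is nonzero, and it is supported on the configurations in which $b_j$ represents the Wu class $v_j(N)$.

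**Lemma 3.5.** Let $X\subset N$ be a compact cubed submanifold. The marginal $\rho_X$ of $\Theta_N$ is a positive multiple of $\Theta_{2X}$, viewed as an operator. In particular, $\rho_X$ does not depend on $N$, and $\rho_X^{1/2}=\Theta_{2X}$.

*Proof.* The field $g$ is in a product of GHZ states, one for each vertex, and for these the claim is clear. Different $j$ decouple, so we fix one and drop the index. Let $Y$ be the closure of $N\setminus X$, let $\Sigma=X\cap Y$, and write $\cup'=\cup_{D-2j+1}$.

The marginal is a sum over pairs $(\nu,b),(\nu',b')$ such that on $Y$ we have $b=b'$ and $\mu=\nu+\nu'$ is closed. By (4), $Y$ contributes the exponent
$$\int_Y\big(q(\mu)+\mu\cup b\big)+\int_\Sigma\mu\cup'\nu .$$
Sum over $b|_Y$ with $b|_\Sigma$ fixed. By Lefschetz duality the result vanishes unless $\mu=\delta\lambda$. In that case the exponent is
$$\vartheta=\int_\Sigma\big(q(\lambda)+\lambda\cup b+\delta\lambda\cup'\nu\big).$$
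Extend $\lambda$ over $X$ and put $\nu''=\nu'+\delta\lambda$, so that $\nu''=\nu$ on $\Sigma$. By (4), $S_X(\nu',b')=S_X(\nu'',b')+\vartheta$. The two copies of $\vartheta$ cancel.

We are left with the sum defining $\Theta_{2X}$, restricted to those $b$ for which $b|_\Sigma$ extends over $Y$. This restriction removes nothing. On the support of $\Theta_{2X}$ the class of $b|_\Sigma$ is $v_j(2X)|_\Sigma=v_j(\Sigma)=v_j(N)|_\Sigma$.

Finally, taking $N=2X$ shows that $\rho_X^2$ is proportional to $\rho_X$. ∎

The density matrices $\rho_X$ therefore define a state $\Theta$ on any cubed manifold without boundary, in particular on $\mathbb R^D$.

**Lemma 3.6.** On $\mathbb R^D$ we have $\Theta\otimes\Theta=W\mathbf 0$ for a finite-depth circuit $W$ of symmetric gates.

*Proof.* Each GHZ state is obtained from a product of uniform superpositions by a rotation in the real plane spanned by these two invariant vectors.

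For the remaining fields, let $X$ be a finite union of bricks from $\mathcal B_1$, and add one more brick $B$. Let $B'$ be $B$ enlarged by one unit. The parts of $2X$ and $2(X\cup B)$ that lie over the closure of the complement of $B'$ coincide, and they form a submanifold as in (T). By Lemma 3.5 the two vectors have the same marginal there. Hence a real orthogonal gate on $B'$ takes $\Theta_{2X}\otimes\mathbf 0$ to $\Theta_{2(X\cup B)}\otimes\mathbf 0$. Real gates on these fields are symmetric.

Add the bricks in the order of their centers modulo $4p$. This prepares $\Theta_{2X}$ in bounded depth, and deep inside $X$ this state is $\Theta\otimes\Theta$. Let $X$ exhaust $\mathbb R^D$ and pass to a subsequence along which every gate converges. ∎

We add to each site a qubit with a $G$-invariant basis. A symmetric gate $u$ then becomes a sum of copies of $u\oplus u$, which is connected to the identity through symmetric gates. Indeed, the symmetric unitaries on a finite set of sites form a product of orthogonal, unitary and symplectic groups. Thus the symmetric circuits used below are equivariant LGAs and can be used in processes.

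Put $w_i(b)=\sum_jq_{i-j}(b_j)$. By Wu's formula this represents the Stiefel–Whitney class $w_i$ when the $b_j$ represent the Wu classes. Consider a $D$-cocycle
$$\omega=\omega_0(g)\,(-1)^{\sum_a x_a(g)\cup P_a(b)}.$$
Here $\omega_0$ is a homogeneous $U(1)$-valued group cocycle, the $x_a$ are homogeneous $\mathbb Z_2$-valued group cocycles, and the $P_a$ are cup products of the $w_i(b)$. It defines a characteristic number $\omega[M]\in U(1)$ of manifolds with $G$-structure.

Let $U_\omega$ be the product of the diagonal operators $\omega^{\pm1}$ over all $D$-simplices, with signs given by orientation. It is symmetric and on-site. On $2X$, with conjugation on the second half, it multiplies $\Theta_{2X}$ by a scalar, since its value depends only on cohomology classes. So it commutes with every $\rho_X$ and preserves $\Theta$.

Let $U_\omega^{\Delta}$ be its restriction to $x_D\in\Delta$, acting on the first copy of $\Theta$. The state $W^*U_\omega^{(0,\infty)}W\mathbf 0$ equals $\mathbf 0$ outside a slab of bounded width around $x_D=0$. Its restriction to the slab is an invariant pure $d$-dimensional state, which we call $\psi_\omega$.

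If $\omega=\omega_0$, the cocycle identity reduces the action of $U_\omega^{(0,\infty)}$ on $\Theta$ to the product of $\omega_0(1,g_0,\dots,g_d)^{\pm1}$ over the simplices of the hyperplane. So $\psi_{\omega_0}$ is in the phase constructed in [2].

**Lemma 3.7.** The phase of $\psi_\omega$ belongs to $\Phi_G^*(d)$. If $\omega^2=1$, its order is at most two.

*Proof.* For a large constant $a$, the operator $W^*U_\omega^{(0,a)}W$ is a symmetric circuit in a slab. It prepares $\psi_\omega\otimes\psi'$, where $\psi'$ is the wall defined by $U_\omega^{(-\infty,a)}$. Thus $\psi'$ is an inverse. If $\omega^2=1$, then $\psi'$ is also the wall defined by $U_\omega^{(a,\infty)}$, and the same circuit takes this wall to $\psi_\omega$. ∎

**Theorem 2.** $Z_M(\psi_\omega)=\omega[M]$ for every folded manifold $M$ with a $G$-structure.

*Proof.* Create $\psi_\omega$ by applying $W$, then $U_\omega^{(0,\infty)}$, then $W^*$, all truncated to the part of $[-5n,5n]^D$ above $x_D=-n/2$. Finally move the slab into layer $0$. On $[n,2n]^D$ the first and third stages trace the same path in opposite directions. Only the second stage contributes to the holonomy, and the second copy of $\Theta$ is a spectator.

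*Step 1: the transported state.* In each piece let $X_i=[\{\hat\phi_i>h_i\}]$ be the cut used by $\mathcal D_i$. By (T), the iterated doubles along the $X_i$ are cubed manifolds, and the preimages in them of the sets $Y(\Gamma)$ are submanifolds. By Lemma 3.5 and induction, the iterated double of the state $\Theta$ is the state $\Theta$ of the iterated double, with the omitted cubes in the state $\mathbf 0$.

The pieces glue to a closed cubed manifold $M'$ with a $G$-structure. It is obtained from $M$ by removing a jagged neighborhood of each $H_i$ and identifying its two sides by $\tau_i$. By Corollary 2.3(1), the vector of $\Theta^M$ is $\Theta_{M'}$, where $g$ now ranges over sections of the bundle on the vertices.

*Step 2: the holonomy.* A step $u$ of the second stage acts on one site. Its effect on the transported state is the unitary $u^M$, the product of $u$ or $\bar u$ over the cubes of $M'$ above that site. This unitary commutes with the operator $J$ of Lemma 3.1. Its expectation value is therefore real and close to $1$, so the step contributes no phase. The holonomy is thus the scalar by which the product of all the steps acts on $\Theta_{M'}$. Since $b_j$ represents $v_j(M')$, this scalar is $\omega[M']$.

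*Step 3: comparison of $M'$ and $M$.* For a small fixed $\varepsilon>0$ let
$$E=\Big\{(p,\eta)\in\big(M\setminus\textstyle\bigcup H_i\big)\times[0,\infty)^k:\ |\eta_i^2-\phi_i(p)|<\varepsilon\Big\}\Big/\sim,$$
where $(p,\eta)\sim(\tau_ip,\eta)$ when $\eta_i=0$. This is a $(D+k)$-manifold with a $G$-structure.

Consider continuous functions $\chi_i$ on $M$ that are invariant under the reflections, negative on $H_i$, and satisfy $|\chi_i-\phi_i|<\varepsilon$. They form a convex set. For each choice the map $(\eta_i^2-\chi_i)_i:E\to\mathbb R^k$ has a compact zero set.

For $\chi_i=\phi_i-\varepsilon/2$ the zero set is a copy of $M$. For the defining functions of the $X_i$, rescaled and modified away from their zeros, it is $M'$. In both cases the map is locally a coordinate projection near its zero set; for $M'$ this follows from (T). Hence $M$ and $M'$ represent the same twisted homology class of $E$, and their Stiefel–Whitney classes are restrictions of those of $E$. Therefore $\omega[M']=\omega[M]$. ∎

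### 3.4 Consequences for the classification

**Theorem 3.** Let $d\ge1$.

1. Let $G=G_0\times\mathbb Z_2^T$ with $G_0$ finite and unitary. Then $\Phi_G^*(d)$ has a direct summand isomorphic to $\mathrm{Hom}(\Omega^O_{d+1}(BG_0),U(1))$.
2. Let $G$ be unitary, and suppose that the torsion subgroup $A$ of $\Omega^{SO}_{d+1}(BG)$ is killed by $2$. This holds for the trivial group and for $G=\mathbb Z_2^r$. Then $\mathrm{Hom}(A,U(1))$ embeds in $\Phi_G^*(d)$.
3. For any finite $G$, two classes in $H^{d+1}(G,U(1))$ that define the same phase differ by a class of odd order.

The subgroups in 1 and 2 are generated by states $\psi_\omega$.

*Proof.* 1. By Lemma 2.4(1), choose a basis $M_1,\dots,M_e$ of the $\mathbb Z_2$-vector space $\Omega_D^O(BG_0)$ consisting of folded manifolds. Unoriented bordism classes are determined by the numbers $\int x\cup P(w)$ [20, §17]. So there are $\pm1$-valued cocycles $\omega_1,\dots,\omega_e$ with $\omega_a[M_b]=(-1)^{\delta_{ab}}$.

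By Lemma 3.7 the states $\psi_{\omega_a}$ define a homomorphism $\mathbb Z_2^e\to\Phi_G^*(d)$. By Propositions 3.3 and 3.4 and Theorem 2, the map $(Z_{M_1},\dots,Z_{M_e})$ is a left inverse.

2. The kernel of $\Omega_D^{SO}(BG)\to\Omega_D^O(BG)$ consists of the multiples of $2$ [20, §16], so it meets $A$ trivially. By Lemma 2.4(2), $A$ has a basis of folded manifolds. Choose dual cocycles as above. The indices show that the resulting homomorphism is injective.

3. By Theorem 2 and Lemma 2.4(3), the ratio of the two classes is a character of $H_D(BG,\mathbb Z)$ that is trivial on a subgroup of odd index. ∎

For time reversal alone, the summands in dimensions $d=1,\dots,7$ are
$$\mathbb Z_2,\quad 0,\quad \mathbb Z_2^2,\quad \mathbb Z_2,\quad \mathbb Z_2^3,\quad \mathbb Z_2,\quad \mathbb Z_2^5.$$
In $d=4$, the state $\psi_\omega$ with $\omega=(-1)^{w_2w_3}$ cannot be disentangled by any LGA, symmetric or not. For unitary $G=\mathbb Z_2$ and $d=4$, part 2 gives a phase with the beyond-cohomology response considered in [12], and it differs from all group cohomology phases.

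**Remark 3.1.** For a general state we have not shown that $Z_M(\psi)$ is independent of the folding and of the ultrafilter. This affects only the choice of a complement in Theorem 3(1). On the states $\psi_\omega$ the index is a bordism invariant by Theorem 2.

**Remark 3.2.** Folded manifolds have no rational Pontryagin classes, so the method does not address chiral phases. Theorem 3(3) is not expected to hold at odd primes, where a nonzero cohomology class can vanish on all smooth manifolds [21].

## A Proof of Lemma 2.2

The first lemma says that a small conditional mutual information allows a canonical purification to be enlarged by a local isometry. The isometry is that of the Petz recovery map, and the proof adapts the interpolation method of [22]. Related work on canonical purifications and on the local extension of states is in [23, 24].

**Lemma A.1.** Let $\rho$ be a density matrix on $ABC$, of total dimension at most $e^\Lambda$ with $\Lambda\ge2$. Let $\varepsilon=I(A:C|B)$. Then
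$$\big\|\rho_{BC}^{1/2}\rho_B^{-1/2}\rho_{AB}^{1/2}-\rho^{1/2}\big\|_2=O\big((\Lambda\varepsilon)^{1/3}\big).$$

*Proof.* All powers are taken on supports. Put $K_t=\rho_{BC}^{1/2+it}\rho_B^{-1/2-it}$. Since $\mathrm{Tr}_CK_t^*K_t$ is the support projection of $\rho_B$, the map $x\mapsto K_t(x\otimes1_C)$ is a partial isometry of Hilbert–Schmidt spaces.

The entire function
$$F(z)=\mathrm{Tr}\big(\rho^{1-z}\rho_{BC}^z\rho_B^{-z}\rho_{AB}^z\big)$$
is bounded on the strip $0\le\mathrm{Re}\,z\le\frac12$, and $|F|\le1$ on both boundary lines. Also $F(0)=1$ and $F'(0)=-\varepsilon$. Apply the Poisson formula for the strip to the nonnegative harmonic function $1-\mathrm{Re}\,F$ at a real point $z$, divide by $z$, and let $z\to0$. This gives
$$\varepsilon\ge\int_{\mathbb R}\frac{\pi\,dt}{1+\cosh2\pi t}\,\big\|\rho^{1/2+it}-K_t\rho_{AB}^{1/2+it}\big\|_2^2 .$$
So for any $\tau\le1$ the norm is $O(\sqrt{\varepsilon/\tau})$ at some $t\in[0,\tau]$.

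We now replace $t$ by $0$. Every density matrix $\sigma$ involved satisfies $\mathrm{Tr}\,\sigma\log^2\sigma=O(\Lambda^2)$, and therefore $\|\sigma^{1/2+it}-\sigma^{1/2}\|_2=O(\Lambda\tau)$. For the same reason,
$$\|(K_t-K_0)\rho_{AB}^{1/2}\|_2=\|(K_t-K_0)\rho_B^{1/2}\|_2=\|\rho_{BC}^{1/2+it}\rho_B^{-it}-\rho_{BC}^{1/2}\|_2=O(\Lambda\tau).$$
Take $\tau=\varepsilon^{1/3}\Lambda^{-2/3}$. If this exceeds $1$, the claim is trivial. ∎

We may also form $K_0$ from a nearby density matrix $\sigma_{BC}$, since
$$\|(K_0^\sigma-K_0^\rho)\rho_{AB}^{1/2}\|_2=\|K_0^\sigma\rho_B^{1/2}-\rho_{BC}^{1/2}\|_2\le2\|\sigma_{BC}-\rho_{BC}\|_1^{1/2}. \tag{5}$$

The next lemma explains the choice of $h$. The bits around a grid point form a binary counter, and a mutual information of polynomial size decreases along all $2^m$ of its values.

**Lemma A.2.** Let $U$ have range $r$, and let $S\cup\{x\}\subset\ell\mathbb Z^D$ lie in a small box. Let $A$ be the part of $Y_S$ at distance at least $5\ell$ from $x$, let $B=Y_S\setminus A$, and let $C=Y_{S\cup\{x\}}\setminus Y_S$. In the state $U\mathbf 0$,
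$$\mathbb E\,I(A:C|B)=O(2^{-m}n^D).$$

*Proof.* Fix all bits except those at $x$, and encode these as $t=\sum_j2^{j-1}t_{x,j}$. Write $h_t$, $Y_t$ and $Y_t'$ for the corresponding $h$, $Y_S$ and $Y_{S\cup\{x\}}$. The set $A$ does not depend on $t$. Put
$$I_t=I(A:Y_t\setminus A),\qquad I_t'=I(A:Y_t'\setminus A).$$
Then $I(A:C|B)=I_t'-I_t$. We claim that
$$I'_{t+1}\le I_t. \tag{6}$$
This implies $\sum_t(I'_t-I_t)\le I'_0=O(n^D)$, which proves the lemma.

In passing from $t$ to $t+1$, some bit $j$ changes from $0$ to $1$ and all lower bits change from $1$ to $0$. Therefore
$$h_{t+1}=h_t+8r\ \text{ where }\big||y-x|-R_j\big|\le4r,\qquad h_{t+1}\ge h_t\ \text{ where }|y-x|\ge R_j. \tag{7}$$
Both regions are farther than $2\ell$ from $x$, so adding $x$ to $S$ has no effect in them.

Let $\mathcal N$ be the channel that applies $U^*$, resets the sites within $R_j$ of $x$ to $|0\rangle$, and applies $U$. It preserves $U\mathbf 0$ and acts only on the ball $E$ of radius $R_j+r$ around $x$. By the second part of (7), $Y'_{t+1}\setminus E\subset Y_t$.

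Let $a$ be an observable on $Y'_{t+1}\cap E$. Every site $y$ in the support of $\mathcal N^*(a)$ is within $2r$ of $Y'_{t+1}$ and satisfies $\big||y-x|-R_j\big|\le r$. Let $z$ be the center of a brick containing $y$. Some brick selected for $Y'_{t+1}$ has its center $z'$ within $3r$ of $y$, hence within $4r$ of $z$. By the first part of (7), the function
$$\min(\phi,\,2\ell-\mathrm{dist}(\cdot,S))-h_t$$
exceeds $8r$ at $z'$. It is 2-Lipschitz, so it is positive at $z$. Hence $y\in Y_t$.

Thus $\mathcal N^*$ maps observables on $Y'_{t+1}$ to observables on $Y_t$, acts trivially on the factor $A$, and preserves the state. The data processing inequality gives (6). ∎

*Proof of Lemma 2.2.* For a grid point $x$, define $B$ and $C$ as in Lemma A.2, taking for $S$ the points of earlier color within $10\ell$ of $x$. Form the partial isometry $K_0$ from $\psi_{BC}$. Put the doubled sites of $C$ initially in the state $\mathbf 0$, and extend $K_0$ to a unitary gate $W_x$ on the doubled sites within $5\ell$ of $x$. Let $W$ be the product of these gates in the order of colors. Its range is $O(\ell)$.

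Fix $\Gamma$. The set $S(\Gamma)$ contains the backward light cone of $\Gamma$, so only its gates affect $(W\mathbf 0)_\Gamma$. List its points in the order of colors, and let $S$ be the set of points preceding $x$. Since $S(\Gamma)$ is closed, this $S$ gives the same sets $B$ and $C$ that were used for $W_x$.

Conditional mutual information is nonnegative and additive under tensor products. By (1) and the Fannes inequality, its value in $\psi$ is at most its value in $U\mathbf 0$ plus $O(n^{-\infty})$. Now apply Lemma A.2, Markov's inequality and a union bound. With probability $1-O(n^{-\infty})$, we get $I(A:C|B)=O(n^{-\infty})$ for all $\Gamma$ and $x$ simultaneously.

By Lemma A.1 and (5),
$$W_x\big(\psi_{Y_S}^{1/2}\otimes\mathbf 0\big)\approx\psi_{Y_{S\cup\{x\}}}^{1/2}\otimes\mathbf 0 .$$
Induction over $S(\Gamma)$ proves part 1.

If $\phi>\ell$ on $\Gamma^+$, then $Y=Y(\Gamma)$ contains the $\ell$-neighborhood of $\Gamma$. In $U\mathbf 0$ the set $\Gamma$ is uncorrelated with the complement of $Y$. It is therefore uncorrelated with the purifying system in every purification of $(U\mathbf 0)_Y$. The canonical purification is $\approx\psi_Y^{1/2}\otimes\psi_Y'^{1/2}$, so $(\mathcal D_\phi\psi)_\Gamma\approx\psi_\Gamma\otimes\bar\psi_\Gamma$. If $\phi<0$ on $\Gamma^+$, then $Y$ is empty. ∎

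## B Proof of Lemma 2.4

Call a closed manifold *split* if its tangent bundle is stably a sum of real line bundles. For a line bundle $L$ on a finite complex, $L-1$ has finite order in $KO$. So it is equivalent to ask that the stable normal bundle be such a sum. Products of split manifolds are split, and so are hypersurfaces in them.

**Lemma B.1.** Every split manifold of dimension $D\ge2$ can be folded.

*Proof.* Let $TM$ be stably $L_1\oplus\dots\oplus L_k$. Choose sections $y_i$ of the $L_i$ with mutually transverse zero sets $H_i$. Using compatible tubular neighborhoods, choose commuting reflections $\tau_i$ near the $H_i$ such that $\tau_i$ changes the sign of $y_i$ only.

Near a point on the mirrors with $i\in I$, use the invariant functions $(u_i=y_i^2,z)$ as coordinates. The Jacobians between such coordinate systems define a bundle $T'$ of rank $D$, with a natural map $\iota:TM\to T'$. A folding is a map to $\mathbb R^D$ that is an immersion in these coordinates. The sequence
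$$0\to TM\xrightarrow{(\iota,\,dy)}T'\oplus\bigoplus_iL_i\xrightarrow{(v,\eta)\,\mapsto\,(du_i(v)-2y_i\eta_i)_i}\mathbb R^k\to0$$
is exact, so $T'$ is stably trivial.

On each component, $T'$ is therefore trivial outside a disc, and its clutching class is a multiple of that of $TS^D$. Adding a small spherical mirror subtracts this generator, since the sphere folded along its equator has trivial $T'$. A spherical mirror placed inside another one adds the generator. After adding one more mirror made of spheres, we may assume that $T'$ is trivial.

Apply the relative Smale–Hirsch theorem [25] in the coordinates $(u,z)$. Do this first near the strata of $\bigcup H_i$, starting with the deepest, and then on the complement of finitely many discs that miss the mirrors. We obtain $f$ outside these discs, with $df$ homotopic to the trivialization of $T'$. The trivialization extends over each disc, so the immersed boundary sphere is regularly homotopic to a round one.

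We finish with Poénaru's folding construction [26, §2.1.3]. Divide the regular homotopy into steps so small that each sphere is a graph in an immersed collar of the previous one. Move forward to the end of this collar, fold, move back to the next sphere, and fold again. Fill the last sphere with a standard disc. The new folds form one further mirror. ∎

It remains to prove Lemma 2.4 for split manifolds. We use standard facts about bordism from [20, 27].

*Part 1.* For a closed manifold $N$, the bundle of full flags in $TN$ is split. Some monomial in the classes $w_1$ of its tautological lines is nonzero on the fundamental class of a fiber. The dual intersection of hypersurfaces is a split manifold that maps to $N$ with odd degree. So split manifolds represent all mod 2 homology classes of any space $X$.

Representatives of a homology basis generate $\Omega^O_*(X)$ over $\Omega_*^O$. This ring is generated by real projective spaces and Milnor hypersurfaces, which are split.

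*Part 2.* Suppose $2[M]=0$ in $\Omega_D^{SO}(X)$. Gluing the two boundary copies of $M$ in a null-bordism gives a closed manifold in which $M$ is dual to $w_1$. Taking the dual of $w_1$ is a homomorphism $\Omega^O_{D+1}(X)\to\Omega_D^{SO}(X)$, and it preserves split manifolds. Now apply part 1.

*Part 3.* The argument is a variant of Wall's analysis of oriented bordism; compare [28, §II.7]. Localize at $2$. Let $T_k$ be the Thom spectrum of $\sum_{i\le k}(L_i-1)$ over the classifying space of the kernel of the sum map $\mathbb Z_2^k\to\mathbb Z_2$. Let $T=\mathrm{colim}\,T_k$. Direct sum gives pairings $T_k\wedge T_a\to T_{k+a}$. The integral homology of $T$ is killed by $2$ in positive degrees.

It suffices to find a section of the Thom class $T\to H\mathbb Z$. Indeed, let $\sigma$ be the line bundle on $BG$ given by the antiunitary elements. Smashing the section with the Thom spectrum of $\sigma-1$ represents an odd multiple of each class in $H_D(BG,\mathbb Z)$ by a split manifold with $G$-structure.

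Let $S/2$ be the Moore spectrum, and let $\beta$ denote the Bockstein. The spectrum $T/2=T\wedge S/2$ describes split manifolds whose $w_1$ is pulled back from the generator $u$ on $\mathbb{RP}^1$. For split $N$, the hypersurface in $N\times\mathbb{RP}^1$ dual to $w_1(N)+u$ is of this kind and has odd degree over $N$. So $T/2$ represents all mod 2 homology classes.

By Spanier–Whitehead duality, every finite skeleton of $H\mathbb Z_2$ maps to some $T_a/2$ by a map that is the unit on the bottom cell. On the 1-skeleton $S/2$, this map differs from the standard one by $e\beta$, where $e\in\pi_1(T_a/2)=\pi_1(T_a)\otimes\mathbb Z_2$. Smashing with $T_k$ and using $2e=0$, we obtain:

**(∗)** If $y\in\pi_*(T/2)$ has zero image in $H_*(T/2)=H_*(T;\mathbb Z_2)$ and $\beta y$ is divisible by $2$, then $y=0$.

In particular, $\pi_qT\otimes\mathbb Z_2$ injects into $H_q(T;\mathbb Z_2)$. Hence there is a map
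$$T\to P=H\mathbb Z\times\prod_{q>0}\Sigma^qH(\pi_qT\otimes\mathbb Z_2)$$
that induces the quotient maps on homotopy groups. Its fiber $F$ has $\pi_qF=2\pi_qT$ for $q>0$, and no other homotopy groups.

Suppose $F\ne0$, and take $x\neq0$ in its lowest group $\pi_qF=H_qF$. Its image in $H_qT$ is divisible by $2$, hence zero. So $x=\partial z$ for some $z\in H_{q+1}P$. This group is killed by $2$, so $z=\beta z'$ with $z'\in H_{q+2}(P/2)$.

The Hurewicz map is onto one degree above the bottom. Thus $\partial z'\in H_{q+1}(F/2)$ comes from some $y\in\pi_{q+1}(F/2)$, and $\beta y=\pm x$. The image of $y$ in $\pi_{q+1}(T/2)$ satisfies the hypotheses of (∗), so it vanishes. Then $x$ vanishes in $\pi_qT$, which is a contradiction.

Therefore $T\simeq P$, and the section exists. ∎
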